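\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Luttinger surgery, homotopy $K3$ surfaces, and four-manifolds with no Hurwitz-type bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $K3\#(\s^2\times\s^2)$, which has no smooth $\s^1$-action, carries a homologically trivial smooth $\Z_n$-action for every odd $n$. This gives a negative answer to W.~Chen's question on the existence of Hurwitz-type bounds, even for simply connected $4$-manifolds. The actions come from homologically trivial symplectic $\Z_n$-actions on homotopy $K3$ surfaces, and these disprove a bound proposed by Chen for spin manifolds of nonzero signature. We also construct two non-simply connected $4$-manifolds without $\s^1$-actions. The group $\Q/\Z$ acts freely on the first. The second has nonzero Seiberg-Witten invariant and a $\Z_p$-action for every prime $p$.
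\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much finite symmetry a $4$-manifold can have when it has no continuous symmetry. Actions are effective, and manifolds are closed and connected unless a boundary is indicated.

\vspace{3mm}

{\it Problem 1 {\em (\cite[Main Question]{C0}, \cite[Question 4.1]{C})}: Decide whether the primes $p$ for which $\Z_p$ acts smoothly on a given smooth $4$-manifold must be bounded, when the manifold has no smooth $\s^1$-action.}

\vspace{3mm}

An upper bound for these primes is called a {\it Hurwitz-type bound}. Chen \cite{C0} obtained such bounds in the holomorphic and symplectic settings. He also showed, using exotic rational elliptic surfaces, that a bound for smooth actions cannot depend on the homeomorphism type alone. The closest result to ours is \cite[Theorem 1.1]{C1}. It provides, for each $n\geq 2$, a $4$-manifold with a smooth $\Z_n$-action and no smooth $\s^1$-action, whose homology, intersection form and nonzero Seiberg-Witten invariant are independent of $n$. In both constructions the manifold varies with the order of the action, so Problem 1 was left open. We show that one manifold suffices, and that it can be a familiar simply connected one.

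\begin{theorem}\label{main}
Let $X=aK3\,\#\,b(\s^2\times\s^2)$, where $a,b\geq 1$, with its standard smooth structure. Then $X$ has no smooth $\s^1$-action, while for every odd $n$ it has a smooth $\Z_n$-action which is trivial on integral homology.
\end{theorem}

\noindent{\bf Remarks}
(1) The range of $n$ is optimal. By Matumoto \cite{Mat} and Ruberman \cite{Rub}, a simply connected spin $4$-manifold with a homologically trivial smooth involution has signature zero. It follows also that for large $k$ the group $\Z_{2^k}$ does not act smoothly on $X$ at all.

(2) In higher dimensions, manifolds with cyclic actions of unbounded order and no $\s^1$-action arise from work of Assadi and Burghelea \cite{AB} and of Cappell, Weinberger and Yan \cite{CWY}; see Mundet i Riera \cite{Mu}. In dimension four, Edmonds \cite{Ed} constructed locally linear, homologically trivial $\Z_p$-actions on every simply connected manifold for every prime $p>3$. Kiyono \cite{Ki} showed that many actions of this kind are not smoothable.

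\vspace{3mm}

By the theorem of Atiyah and Hirzebruch \cite{AH}, a spin $4$-manifold of nonzero signature has no smooth $\s^1$-action in any smooth structure. For these manifolds Chen proposed a stronger form of boundedness.

\vspace{3mm}

{\it Problem 2 {\em (\cite[Problem 3]{C1}, \cite[Question 4.4]{C})}: Fix the homeomorphism type of a smooth, simply connected, spin $4$-manifold of nonzero signature. Decide whether one Hurwitz-type bound serves for all of its smooth structures.}

\vspace{3mm}

This fails already for the homeomorphism type of the $K3$ surface.

\begin{theorem}\label{k3}
For every odd $n\geq 3$ there is a symplectic $4$-manifold $X_n$, homeomorphic to $K3$, with a homologically trivial symplectic $\Z_n$-action. The fixed set of each nontrivial element consists of four $2$-spheres and sixteen points.
\end{theorem}

\begin{corollary}\label{all}
Let $X$ be a simply connected, smoothable $4$-manifold with even intersection form, such that $b_2(X)\geq\frac{11}{8}|\sign(X)|>0$. For every odd $n$, some smooth structure on $X$ admits a homologically trivial smooth $\Z_n$-action.
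\end{corollary}

\noindent{\bf Remarks}
(1) Thus the answer to Problem 2 is negative for every homeomorphism type it concerns, except possibly for counterexamples to the $11/8$-conjecture.

(2) The canonical class of $X_n$ is nonzero (Lemma \ref{canonical}), and it is a Seiberg-Witten basic class by Taubes \cite{T}. So $X_n$ has nonzero Seiberg-Witten invariant and is not diffeomorphic to $K3$. A nonzero canonical class is unavoidable here, by the rigidity theorem of Chen and Kwasik \cite{CK}.

(3) We do not settle the case $b=0$ of Theorem \ref{main}. In particular, the old question of whether the standard $K3$ surface has a homologically trivial periodic diffeomorphism remains open; see Baraglia \cite{Bar} for recent work on it.

\vspace{3mm}

The manifolds of \cite[Theorem 1.1]{C1} have two features which those of Theorem \ref{main} lack: every order $n$ occurs, and the Seiberg-Witten invariant is nonzero. Each feature can be realized on a single manifold if we allow a fundamental group.

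\begin{theorem}\label{torsion}
There are smooth oriented $4$-manifolds $X'$ and $X''$, with no smooth or locally linear $\s^1$-action, such that:
\begin{itemize}
\item[(a)] The discrete group $\Q/\Z$ acts freely on $X'$ by diffeomorphisms. In particular, $X'$ has a free smooth $\Z_n$-action for every $n$.
\item[(b)] $X''$ has the cohomology ring of $T^4$ and nonzero Seiberg-Witten invariant. The subgroup of odd order elements of $\Q/\Z$ acts freely on $X''$ by diffeomorphisms, and $X''$ has a smooth involution.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks}
(1) The manifold $X''$ is the mapping torus of a sphere twist on a reducible $3$-manifold. The idea of using a mapping torus whose monodromy has finite order only up to homotopy appears in high dimensions in \cite{CWY,Mu}. For the nontriviality and non-realizability of sphere twists, see Hendriks \cite{Hen} and L.~Chen and Tshishiku \cite{CT}.

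(2) We do not know a single manifold without $\s^1$-actions which has $b_2^+>1$, nonzero Seiberg-Witten invariant, and $\Z_n$-actions for all $n$.

\vspace{3mm}

In Section 2 we prove Theorem \ref{k3}, by killing the fundamental group of an elliptic surface with equivariant Luttinger surgeries. In Section 3 we show that one stabilization makes $X_n$ standard, however large $n$ is, and we deduce Theorem \ref{main} and Corollary \ref{all}. Section 4, which is independent of the others, contains an obstruction to $\s^1$-actions and the proof of Theorem \ref{torsion}.

\section{Equivariant Luttinger surgery and homotopy $K3$ surfaces}

Fix an odd integer $n\geq 3$ and put $g=n-1$. We begin with an elliptic surface over a curve of genus $g$. It has a $\Z_n$-action, and its Euler characteristic and signature are those of $K3$. We then remove its fundamental group by Luttinger surgery \cite{L,ADK}, a method familiar from constructions of small exotic manifolds such as \cite{FPS}.

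The first ingredient is the base curve. Let $P$ be the quotient of the torus $\C/(2\Z+2i\Z)$ by $z\mapsto -z$. It is the double of the unit square, with corners $p_1=0$, $p_2=1$, $p_3=1+i$, $p_4=i$. Let $F\to P$ be the $\Z_{2n}$-cover, branched at the corners, in which a small positive loop around $p_j$ has monodromy $(-1)^j\in\Z_{2n}$. Each $p_j$ has a single preimage $x_j\in F$. Since $n$ is odd, we may write
$$
\Z_{2n}=G\times\langle\sigma\rangle,\qquad G\cong\Z_n,\quad \sigma^2=1.
$$
The quotient $F/G$ is the original torus. So $dz$ pulls back to a $G$-invariant holomorphic $1$-form on $F$, with $\sigma^*dz=-dz$. Put $\Sigma=F/\sigma$. By the Riemann-Hurwitz formula, $\Sigma$ has genus $g$. Let $D_j\subset\Sigma$ be the disc lying over the $\frac14$-neighborhood of $p_j$. Finally, let $\alpha,\beta\subset P$ be the images of the lines $\operatorname{Im}z=\frac12$ and $\operatorname{Re}z=\frac12$. They are simple closed curves of length $2$.

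\begin{lemma}\label{chain}
The preimage of $\alpha\cup\beta$ in $\Sigma$ is a union of simple closed curves $c_k$, $k\in\Z_{2n}$, with the following properties.
\begin{itemize}
\item[(1)] The curves of odd index cover $\alpha$ and those of even index cover $\beta$. The group $G$ permutes each family freely and transitively. Every $c_k$ lifts to a closed curve in $F$.
\item[(2)] The curve $c_k$ meets each of $c_{k-1}$ and $c_{k+1}$ transversely in one point, and misses the others.
\item[(3)] A regular neighborhood of the union of any $2g$ consecutive curves has a disc as its complement. In particular, these curves normally generate $\pi_1(\Sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each of $\alpha,\beta$ bounds a disc containing two adjacent corners, so its monodromy in $\Z_{2n}$ is zero. This gives (1).

The curves $\alpha,\beta$ meet in two points $q,q'$ and cut $P$ into four bigons, each containing one corner. Take lifts $\alpha_0,\beta_0\subset\Sigma$ through a common lift of $q$. The lifts of $q'$ on $\alpha_0$ and on $\beta_0$ differ by the monodromy around a bigon, which is a generator $\gamma$ of $G$. So $\gamma^j\alpha_0$ meets exactly $\gamma^j\beta_0$ and $\gamma^{j+1}\beta_0$, once each. This gives (2).

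A regular neighborhood of a linear chain of $2g$ curves has genus $g$ and one boundary component. As $\Sigma$ has genus $g$, (3) follows.
\end{proof}

The second ingredient is an analogue of the Kummer surface. Let $E=\C/(\Z+i\Z)=\s^1_s\times\s^1_t$, with coordinate $w=s+it$. The involution $\iota=(\sigma,-1)$ of $F\times E$ has sixteen fixed points. Let $S$ be the minimal resolution of $(F\times E)/\iota$, and let $pr:S\to\Sigma$ be the projection. It has four singular fibers
$$
\Phi_j=2C_j+\Theta_{j1}+\Theta_{j2}+\Theta_{j3}+\Theta_{j4},\qquad j=1,\dots,4,
$$
where $C_j$ is the sphere coming from $\{x_j\}\times E$ and the $\Theta_{jl}$ are the exceptional spheres. The action of $G$ on $F$ induces a holomorphic action on $S$. The $\iota$-invariant form $dz\wedge dw$ induces a holomorphic $2$-form $\Omega$ on $S$.

\begin{lemma}\label{surface}
The surface $S$ has the following properties.
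\begin{itemize}
\item[(1)] $\chi(S)=24$, each $pr^{-1}(D_j)$ is simply connected, and $pr_*:\pi_1(S)\to\pi_1(\Sigma)$ is an isomorphism.
\item[(2)] The divisor of $\Omega$ is $\frac{n-1}{2}(\Phi_1+\Phi_2+\Phi_3+\Phi_4)$.
\item[(3)] The fixed set of each nontrivial element of $G$ consists of the four spheres $C_j$ and one further point on each $\Theta_{jl}$.
\item[(4)] There is a $G$-invariant K\"ahler form $\omega$ on $S$ which equals the flat product form outside $\bigcup_j pr^{-1}(D_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\chi(S)=\frac12(0-16)+2\cdot16=24$. The set $pr^{-1}(D_j)$ deformation retracts onto a tree of spheres. The rest of $S$ is a torus bundle over $\Sigma\setminus\bigcup_jD_j$, with the section $w=0$. By van Kampen's theorem, gluing in the $pr^{-1}(D_j)$ kills exactly the normal subgroup generated by the fiber group and the boundary loops of this section. This proves (1).

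Near a fixed point of $\iota$, take coordinates $(u,v)$ with $z=u^n$ and $w=v$ up to additive constants. Then $\iota(u,v)=(-u,-v)$, and a nontrivial element of $G$ acts by $(u,v)\mapsto(\zeta u,v)$, where $\zeta\neq1$ has odd order. The resolution has the two charts $(\xi,\eta)=(u/v,v^2)$ and $(\xi',\eta')=(v/u,u^2)$. In these, $pr$ is given by $u^2=\xi^2\eta=\eta'$, and
$$
\Omega=\tfrac n2\,(\xi^2\eta)^{\frac{n-1}{2}}\,d\xi\wedge d\eta
=\tfrac n2\,(\eta')^{\frac{n-1}{2}}\,d\eta'\wedge d\xi'.
$$
This gives (2). The action in the two charts is $(\zeta\xi,\eta)$ and $(\zeta^{-1}\xi',\zeta^2\eta')$. Since $\zeta^2\neq1$, and since $G$ acts freely on $\Sigma$ away from the centers of the $D_j$, we obtain (3).

For (4), choose a $\Z_{2n}$-invariant area form on $F$ which is Euclidean in $u$ near each $x_j$ and Euclidean in $z$ outside slightly larger discs. Add $ds\wedge dt$. At each singular point of the quotient, graft in a small Eguchi-Hanson form, as in the Kummer construction. The grafting is $U(2)$-invariant, hence $G$-invariant.
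\end{proof}

The third ingredient is the surgery. Choose lifts $\tilde c_k\subset F$ of the $c_k$ which form a $G$-invariant collection, and put $\delta=\frac1{20}$. Near $\tilde c_k$ there are flat coordinates $x\in\R/2\Z$, $y\in[-\delta,\delta]$, in which $\tilde c_k=\{y=0\}$ and $dx+i\,dy$ is a constant multiple of $dz$. We choose them compatibly with $G$. Put $s_k=\frac16$ for odd $k$ and $s_k=\frac13$ for even $k$. The $2n$ sets
$$
\{|y|\leq\delta,\ |s-s_k|\leq\delta\}\subset F\times E
$$
and their images under $\iota$ are pairwise disjoint, because curves of the same parity are disjoint and the levels $\pm\frac16,\pm\frac13$ are more than $2\delta$ apart. So they project to disjoint copies $U_k\subset S$ of $T^2\times D^2$. These miss the $pr^{-1}(D_j)$ and are permuted freely by $G$. On $U_k$ we have $\omega=dx\wedge dy+ds\wedge dt$. Write $U_k=\s^1_t\times V_k$, let $\mu_k$ be the meridian of the solid torus $V_k$, and let $\lambda_k\subset\partial V_k$ be an $x$-circle.

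Fix a smooth function $\varphi(y)$ equal to $0$ near $-\delta$ and to $2$ near $\delta$. Given $\eps=(\eps_k)\in\{0,\pm1\}^{2n}$, cut each $U_k$ along $s=s_k$ and reglue using the transition map
\begin{equation}\label{shear}
(x,y,s,t)\mapsto(x+\eps_k\varphi(y),\,y,\,s,\,t).
\end{equation}
This map is the identity near $|y|=\delta$, so the result is a closed manifold $X_\eps$. In it, $U_k$ has been replaced by $U'_k=\s^1_t\times V'_k$, where $V'_k$ is a solid torus with meridian $\mu_k+\eps_k\lambda_k$ for suitable orientations. When $\eps_k=\pm1$ this is a Luttinger surgery.

\begin{lemma}\label{canonical}
For every $\eps$, the manifold $X_\eps$ is symplectic and spin, with Euler characteristic $24$ and signature $-16$. Its canonical class $\kappa$ is Poincar\'e dual to $\frac{n-1}{2}\sum_j\Phi_j$, and is nonzero.
\end{lemma}

\begin{proof}
The map (\ref{shear}) preserves $\omega$, which therefore descends to $X_\eps$. Choose a compatible almost complex structure agreeing with that of $S$ outside the interiors of the $U'_k$. The map (\ref{shear}) also preserves the vector fields $\partial_x$ and $\partial_t$. They span a Lagrangian plane, so they form a complex frame on all of $U'_k$. Along $\partial U'_k$ the function $\Omega(\partial_x,\partial_t)$ is a nonzero constant. Hence $\Omega$ extends over $U'_k$ as a nowhere vanishing $(2,0)$-form. The formula for $\kappa$ now follows from Lemma \ref{surface}(2). It gives $\kappa\cdot[\omega]>0$ and $\kappa^2=0$. The surgeries do not change $\chi$, so $\kappa^2=2\chi+3\sign$ gives $\sign(X_\eps)=-16$.

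Modulo $2$, the class $\sum_j\Phi_j$ equals $\sum_{j,l}\Theta_{jl}$. The blow-up of $F\times E$ at the fixed points of $\iota$ is a double cover of $S$ branched along $\bigcup\Theta_{jl}$. This cover is trivial over each $U_k$, so $X_\eps$ also has a double cover branched along $\bigcup\Theta_{jl}$. Therefore $\sum\Theta_{jl}=0$ in $H_2(X_\eps;\Z_2)$, and $w_2(X_\eps)=0$.
\end{proof}

\begin{lemma}\label{group}
Each $\mu_k$ is null-homotopic in $S_0=S\setminus\bigcup_l\operatorname{int}U_l$, and
$$
\pi_1(X_\eps)\cong\pi_1(\Sigma)/\langle\!\langle\, c_k:\eps_k\neq0\,\rangle\!\rangle.
$$
In particular, $X_\eps$ is simply connected if $\eps_k\neq0$ for $2g$ consecutive indices $k$.
\end{lemma}

\begin{proof}
Each side of the square meets $\alpha\cup\beta$ exactly once. So a suitable lift of a side is an arc in $\Sigma$ which joins the centers of two discs $D_j,D_{j'}$, crosses $c_k$ once, and misses $pr(U_l)$ for $l\neq k$. Shorten this arc slightly at both ends, and lift it to an arc $e\subset F$ crossing $\tilde c_k$. The annulus $e\times\s^1_s\times\{0\}$ embeds in $S$. It meets $U_k$ in one meridian disc and misses every other $U_l$. Its boundary circles lie in the simply connected subsets $pr^{-1}(D_j)$ and $pr^{-1}(D_{j'})$ of $S_0$. Removing the meridian disc from the annulus exhibits $\mu_k$ as a product of conjugates of two trivial loops in $S_0$.

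It follows that $\pi_1(S_0)\cong\pi_1(S)\cong\pi_1(\Sigma)$, with $\lambda_k$ corresponding to $c_k$. Gluing in $U'_k$ imposes the single relation $\mu_k\lambda_k^{\eps_k}=1$. The last assertion follows from Lemma \ref{chain}(3).
\end{proof}

\noindent{\bf Proof of Theorem \ref{k3}}

\vspace{2mm}

Let $X_n=X_{(1,\dots,1)}$. By Lemmas \ref{canonical} and \ref{group}, it is simply connected and spin, with $b_2=22$ and signature $-16$. So it has the intersection form of $K3$, and it is homeomorphic to $K3$ by Freedman's theorem \cite{Fr}.

The regluing commutes with $G$, so $G$ acts symplectically on $X_n$. It permutes the $U'_k$ freely, so the fixed set of each nontrivial $\gamma\in G$ is still given by Lemma \ref{surface}(3). This set has Euler characteristic $4\cdot2+16=24$. By the Lefschetz formula, $\gamma$ has trace $22$ on $H_2(X_n;\Z)\cong\Z^{22}$. Having finite order, it acts there as the identity. \qed

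\section{Stabilization and the failure of Hurwitz-type bounds}

Write $Z_0\sim Z_1$ when $Z_0\#(\s^2\times\s^2)$ and $Z_1\#(\s^2\times\s^2)$ are diffeomorphic. This is an equivalence relation. Most of this section is spent on the following statement.

\begin{theorem}\label{dissolve}
For every odd $n\geq3$, we have $X_n\sim K3$.
\end{theorem}

We shall pass from $X_n$ to a knot surgery on $K3$, and from there to $K3$, one torus surgery at a time. Each step uses the round handle argument of Baykur and Sunukjian \cite{BS}, in a form which excludes the twisted $\s^2$-bundle.

\begin{lemma}\label{round}
Let $Q$ be a compact $4$-manifold with $\partial Q=\s^1\times T^2$ and $H_1(Q;\Z_2)=0$. For $i=0,1$, let $Z_i=Q\cup(\s^1\times V_i)$, where $V_0,V_1$ are solid tori bounded by $T^2$ whose meridians meet transversely once. If $Z_0$ and $Z_1$ are simply connected and spin, then $Z_0\sim Z_1$.
\end{lemma}

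\begin{proof}
By the condition on meridians, $V_0\cup(T^2\times[0,1])\cup V_1=\partial B^4$. Gluing along $\s^1\times T^2\times[0,1]$, we obtain a cobordism
$$
W=(Q\times[0,1])\cup(\s^1\times B^4)
$$
from $Z_0$ to $Z_1$. The spin structure of $Q$ is unique, so it extends over both $Z_0$ and $Z_1$. Its restriction to $\s^1\times T^2\times[0,1]$ therefore extends over $\s^1\times\partial B^4$. Every spin structure on $\s^1\times\partial B^4$ extends over $\s^1\times B^4$. Hence $W$ is spin.

Divide $\s^1$ into two arcs $J_0,J_1$. Viewed from the end $Z_i$, the set $J_i\times B^4$ is a $2$-handle attached along $J_i\times V_i$. Thus $W$ contains a level $Z$ which is obtained from each $Z_i$ by surgery on a circle. As $Z_i$ is simply connected, $Z$ is the connected sum of $Z_i$ with an $\s^2$-bundle over $\s^2$. As $Z$ is spin, the bundle is trivial for both values of $i$.
\end{proof}

Next we set up the knot surgery of Fintushel and Stern \cite{FS}. Let $D$ be a disc with a complex structure and four marked points. Let $\tilde D\to D$ be the double cover branched at these points, with involution $\sigma$, and let $N$ be the minimal resolution of $(\tilde D\times E)/(\sigma,-1)$. Since $\sigma$ exchanges the two boundary circles of $\tilde D$, we have $\partial N=\partial D\times\s^1_s\times\s^1_t$. Any two choices of $D$ are related by a diffeomorphism which matches the marked points and is holomorphic near them. So $N$, with this description of its boundary, is independent of the choice. The manifold $N\cup(D^2\times E)$ is a Kummer surface, hence diffeomorphic to $K3$. The proof of Lemma \ref{surface}(1) shows that $N$ is simply connected.

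For a knot $K\subset\s^3$, put
$$
K3_K=N\cup\bigl(\s^1\times(\s^3\setminus Nd(K))\bigr),
$$
where $\s^1_t$, $\s^1_s$ and $\partial D$ are matched with the $\s^1$-factor, the meridian of $K$ and the longitude of $K$. We allow any orientations of these circles, and $K3_K$ denotes any of the resulting manifolds; so we need not distinguish $K$ from its mirror image. For the unknot we obtain $K3$. Every $K3_K$ is simply connected, because a knot group is normally generated by the meridian. A degree one map from the exterior of $K$ to a solid torus induces a homology isomorphism $K3_K\to K3$, so $K3_K$ is also spin.

\begin{lemma}\label{framing}
The diffeomorphism type of $K3_K$ is unchanged if $\partial D$ is matched with the longitude plus any multiple of the meridian.
\end{lemma}

\begin{proof}
Join one marked point to $\partial D$ by an arc avoiding the others. Its preimage $\ell\subset\tilde D$ is an arc joining the two boundary circles. It has a thin neighborhood $\ell\times[-1,1]$ on which $\sigma$ reverses both coordinates. Let $h:[-1,1]\to\R$ be a smooth odd function, equal to $0$ near $0$ and to $\frac12$ near $1$. Define $\psi:\tilde D\to\s^1_s=\R/\Z$ to be $\frac12+h(r)$ on $\ell\times\{r\}$ and $0$ elsewhere. Then $\psi\circ\sigma=-\psi$, the map $\psi$ is constant near each fixed point of $\sigma$, and it has degree $\pm1$ on each boundary circle.

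Hence $(x,w)\mapsto(x,w+\psi(x))$ commutes with $(\sigma,-1)$ and is holomorphic near the fixed points. It induces a diffeomorphism of $N$, which on the boundary preserves $[\s^1_s]$ and $[\s^1_t]$ and sends $[\partial D]$ to $[\partial D]\pm[\s^1_s]$. The powers of this diffeomorphism give the lemma.
\end{proof}

Results on undoing knot surgery by one stabilization are due to Auckly \cite{Au}, Akbulut \cite{Ak} and Baykur \cite{Bay}. We need only the following case. Since it matters here that the summand is the untwisted bundle, we give a direct proof.

\begin{lemma}\label{torusknot}
If $K$ is the torus knot $T(2,q)$, with $q\geq1$ odd, then $K3_K\sim K3$.
\end{lemma}

\begin{proof}
First let $K$ be any knot, and let $c$ be an unknot whose linking number $d$ with $K$ is odd. A $\pm1$-surgery on $c$ returns $\s^3$ and turns $K$ into a knot $K'$. It preserves the meridian of $K$ and changes the longitude by a multiple of the meridian. By Lemma \ref{framing}, both $K3_K$ and $K3_{K'}$ are fillings, of the kind considered in Lemma \ref{round}, of
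$$
Q=N\cup\bigl(\s^1\times(\s^3\setminus Nd(K\cup c))\bigr).
$$
Attaching $N$ kills the $\s^1$-factor, the meridian of $K$, and the longitude of $K$, which is homologous to $d$ times the meridian of $c$. So $H_1(Q;\Z)=\Z/d\Z$ has odd order, and Lemma \ref{round} gives $K3_K\sim K3_{K'}$.

Now place a torus knot on the Heegaard torus of $\s^3$, and use the cores of the two solid tori for $c$. For odd $q\geq3$ we obtain moves
$$
T(2,q)\longrightarrow T(2-q,q)\longrightarrow T(2-q,2),
$$
with $|d|=q$ and $|d|=q-2$ respectively. The last knot is the mirror image of $T(2,q-2)$. By induction we arrive at the unknot $T(2,1)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{dissolve}}

\vspace{2mm}

Call $\eps$ {\it admissible} if it has $2g=2n-2$ consecutive nonzero entries. Suppose $\eps$ is admissible, $\eps_k=0$, and $\eps'$ is obtained by changing this entry to $\pm1$. By Lemmas \ref{canonical} and \ref{group}, both $X_\eps$ and $X_{\eps'}$ are simply connected and spin. The complement $Q=X_\eps\setminus\operatorname{int}U_k$ is simply connected too, because $\mu_k$ is null-homotopic in it. So $X_\eps\sim X_{\eps'}$ by Lemma \ref{round}.

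Starting from $(1,\dots,1)$, we may therefore change the signs of the entries one at a time, passing through $0$, and then set the last two entries to $0$. Hence $X_n\sim X_\eps$ for
$$
\eps=(\eps_1,\dots,\eps_{2g},0,0),
$$
whatever the signs $\eps_1,\dots,\eps_{2g}\in\{\pm1\}$.

Let $R\subset\Sigma$ be a regular neighborhood of $c_1\cup\dots\cup c_{2g}$ which contains $pr(U_1),\dots,pr(U_{2g})$ and misses the $D_j$. By Lemma \ref{chain}(3), its complement is a disc containing the four branch points of $F\to\Sigma$. The part of $X_\eps$ over this disc is $N$.

The curves $c_1,\dots,c_{2g}$ generate $H_1(R)$ and lift to $F$, so $R$ lifts to $F$. A lift identifies $pr^{-1}(R)$ with $R\times\s^1_s\times\s^1_t$. In these terms the $k$-th surgery cuts along one of the levels $s=\pm s_k$ and reglues by a Dehn twist about $c_k$. The two values of $\eps_k$ give twists of opposite handedness, and we choose the signs so that all twists are right-handed. The part of $X_\eps$ over $R$ is then $\s^1_t$ times the mapping torus of a product of right-handed twists about $c_1,\dots,c_{2g}$, each occurring once.

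Twists about non-consecutive curves commute, so all such products are conjugate, just as for Coxeter elements of type $A_{2g}$. Their common conjugacy class is the monodromy of the fibered knot $K=T(2,2g+1)$. The mapping torus is thus the exterior of $K$, with longitude $\partial R$ and meridian $\s^1_s$. Hence $X_\eps=K3_K$, and Lemma \ref{torusknot} finishes the proof. \qed

\vspace{3mm}

\noindent{\bf Proofs of Theorem \ref{main} and Corollary \ref{all}}

\vspace{2mm}

We may assume $n\geq3$. At a point of the fixed sphere $C_1\subset X_n$, the tangent representation of $G$ is $\R^2\oplus\C$, where $G$ acts trivially on $\R^2$ and by a faithful character on $\C$. Rotating one factor of $\s^2\times\s^2$ by this character gives a homologically trivial action with the same representation along a fixed sphere. A reflection of $\R^2$ is an orientation-reversing automorphism of the representation. So we can form equivariant connected sums at points of these spheres. For all $a\geq1$ and $b\geq0$ we obtain a homologically trivial smooth $\Z_n$-action on
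$$
aX_n\,\#\,b(\s^2\times\s^2).
$$

If $b\geq1$, we apply Theorem \ref{dissolve} to the copies of $X_n$ in turn, using the same summand $\s^2\times\s^2$ each time. The diffeomorphisms preserve orientation, since the signatures are equal and nonzero. This identifies our manifold with $aK3\,\#\,b(\s^2\times\s^2)$. The latter is spin with signature $-16a\neq0$, so it has no smooth $\s^1$-action by \cite{AH}. Theorem \ref{main} follows.

Let $X$ be as in Corollary \ref{all}. By Rokhlin's theorem we can orient $X$ so that $\sign(X)=-16a$ with $a\geq1$. Then $b_2(X)=22a+2b$ with $b\geq0$. By the classification of indefinite even unimodular forms and \cite{Fr}, $X$ is homeomorphic to $aX_n\,\#\,b(\s^2\times\s^2)$. \qed

\section{A constraint on $\s^1$-four-manifolds and actions of $\Q/\Z$}

The manifolds of Theorem \ref{torsion} are assembled from pieces glued along copies of $\s^1\times\s^2$, as in the fiber-sum decompositions of \cite{C2}. Each piece has an $\s^1$-action, and the following theorem will show that the union has none.

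\begin{theorem}\label{obstruction}
Let $M_1,M_2$ be oriented aspherical $3$-manifolds. Let $X$ be a smooth oriented $4$-manifold with
$$
\pi_1(X)=A\times\Gamma,\qquad\Gamma=\Gamma_0*\pi_1(M_1)*\pi_1(M_2),
$$
where $A$ is a nontrivial cyclic group and $\Gamma_0$ is free. Let $f_i:X\to M_i$ induce the projection onto $\pi_1(M_i)$, and let $\phi_i:X\to\s^3$ be the composite of $f_i$ with a map of degree one. Suppose that a regular fiber of $f_1$ represents a generator of $A\subset H_1(X;\Z)$.

If $X$ has a locally linear $\s^1$-action, then $\phi_1$ is homotopic to $r\circ\phi_2$ for some $r\in O(4)$.
\end{theorem}

\begin{proof}
Let $\pi:X\to Y$ be the orbit map. The space $Y$ is a compact orientable $3$-manifold, possibly with boundary \cite{F}. The map $\pi_*$ on fundamental groups is onto, since paths lift and orbits are connected. Its kernel is the normal subgroup $A'$ generated by the orbits. Indeed, the action and the tubes around its orbits lift to the cover of $X$ corresponding to $A'$, so this cover is pulled back from a cover of $Y$.

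The class $h$ of a principal orbit is central, and $\Gamma$ has trivial center, so $h\in A$. Every exceptional orbit has a positive power equal to $h$, and $\Gamma$ is torsion-free, so $A'\subset A$. As $M_i$ is aspherical, it follows that $f_i$ is homotopic to $g_i\circ\pi$ for some $g_i:Y\to M_i$.

The fiber of $f_1$ is Poincar\'e dual to the image under $\pi^*g_1^*$ of a generator of $H^3(M_1;\Z)$. This class is nonzero, so $H^3(Y;\Z)\neq0$ and $Y$ is closed. The pull-back of a generator of $H^3(Y;\Z)$ is dual to $\pm h$. Thus $\deg(g_1)\,h$ generates $A$, which gives $A'=A$ and $\pi_1(Y)=\Gamma$.

By the Kneser-Stallings theorem \cite[Chapter 7]{He}, we can write $Y=Y_0\#Y_1\#Y_2$ with $\pi_1(Y_0)$ free and $\pi_1(Y_i)\cong\pi_1(M_i)$ for $i=1,2$. The last two groups are one-ended, so $Y_1$ and $Y_2$ are aspherical. By the uniqueness of free product decompositions, we may number them so that $\pi_1(Y_i)$ is conjugate in $\Gamma$ to $\pi_1(M_i)$. Up to homotopy $g_i$ factors through $Y_0\vee Y_1\vee Y_2$. It is a homotopy equivalence on $Y_i$, and on each other summand it factors through a graph. Hence $\deg g_i=\pm1$.

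So $\phi_1$ and $\phi_2$ are homotopic to composites of $\pi$ with maps $Y\to\s^3$ of degree $\pm1$. Maps $Y\to\s^3$ are classified up to homotopy by their degree, and the theorem follows.
\end{proof}

To construct the actions we need some notation. We regard $\s^1$ as $\R/\Z$. Let $\rho_\theta$ be the rotation of $\R^3$ by $2\pi\theta$ about a fixed axis, and let $\tau(\theta,x)=(\theta,\rho_\theta x)$ be the Gluck twist of $\s^1\times\s^2$. For a $3$-manifold $M$, let $M^\circ$ be the complement of an open ball, with a fixed collar $\s^2\times[0,1]$ of its boundary. The ring $\hat\Z=\varprojlim\Z_n$ is the product of the rings of $p$-adic integers, and it acts on $\Q/\Z$ by multiplication. The next lemma uses successive conjugations, in the manner of Anosov and Katok \cite{AK}.

\begin{lemma}\label{extend}
For every $k\in2\hat\Z$, there is a free action of $\Q/\Z$ on $\s^1\times M^\circ$ by diffeomorphisms which is given on the collar by
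$$
q\cdot(\theta,x,r)=(\theta+q,\rho_{kq}x,r).
$$
\end{lemma}

\begin{proof}
The loop $\theta\mapsto\rho_{2\theta}$ is null-homotopic in $SO(3)$. So there is a smooth loop $h_\theta$ of diffeomorphisms of $M^\circ$ equal to $\rho_{2\theta}\times\mathrm{id}$ on the collar. For $d\in\Z$ put $H_d(\theta,y)=(\theta,h_{d\theta}(y))$. This diffeomorphism equals $\tau^{2d}\times\mathrm{id}$ on the collar. It commutes with the translation $R_q(\theta,y)=(\theta+q,y)$ whenever $dq=0$.

Write $k=2\sum_{j\geq1}d_j$ in $\hat\Z$, with integers $d_j$ divisible by $j!$, and put $\Psi_j=H_{d_1}\circ\dots\circ H_{d_j}$. For $q\in\Q/\Z$, the diffeomorphism $\Psi_jR_q\Psi_j^{-1}$ is independent of $j$ once $j!\,q=0$, and we let $q$ act by it. Any two elements are conjugated by a common $\Psi_j$, so this is an action. It is free because translations are. For large $j$ we have $2(d_1+\dots+d_j)q=kq$, which gives the formula on the collar.
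\end{proof}

Whenever $\s^1\times M_i^\circ$ is a piece of a $4$-manifold $X$, we let $f_i:X\to M_i^\circ/\partial M_i^\circ=M_i$ be the projection on this piece and constant elsewhere. A regular fiber of $f_i$, or of $\phi_i$, is then a circle $\s^1\times\{y\}$ with its product framing.

\vspace{3mm}

\noindent{\bf Proof of Theorem \ref{torsion}}

\vspace{2mm}

{\bf Part (a).} Let $(t_1,t_2)\in T^2$ act on two copies of $\s^1\times D^2$ by
$$
(\theta,z)\mapsto(\theta+t_1,\,e^{2\pi it_2}z)\quad\text{and}\quad
(\theta,z)\mapsto(\theta+3t_1+5t_2,\,e^{2\pi i(2t_1+3t_2)}z).
$$
Both boundaries are free orbits. Gluing them equivariantly gives a lens space $L$, in which the two meridians are the classes $(0,1)$ and $(5,-3)$ of $H_1(T^2)$. So $\pi_1(L)=\Z_5$. It is generated by either of the cores $\gamma_1,\gamma_2$, and the class $(1,0)$ shows that $[\gamma_1]=3[\gamma_2]$.

Let $e\in\hat\Z$ have $3$-adic component $1$ and all other components $0$. Put $u=3+5e$ and $v=2+3e$. Then $u$ is a unit of $\hat\Z$, and $e,v\in2\hat\Z$. Let $q\in\Q/\Z$ act on $\s^1\times L$ trivially on the first factor and by $(q,eq)\in T^2$ on the second. On the two solid tori, $q$ translates $\theta$ by $q$ and by $uq$, so the action is free. The circles $\{pt\}\times\gamma_i$ have invariant neighborhoods $\s^1\times B^3$, on which the action is
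$$
(\theta,x)\mapsto(\theta+q,\rho_{eq}x)\quad\text{and}\quad(\theta,x)\mapsto(\theta+uq,\rho_{vq}x).
$$

Define $X'$ by replacing these neighborhoods with $\s^1\times M_1^\circ$ and $\s^1\times M_2^\circ$, where $M_1=M_2=T^3$. The action extends freely over the first new piece by Lemma \ref{extend} with $k=e$. On the second we use the lemma with $k=v/u$, and precompose with the automorphism $q\mapsto uq$. Thus $\Q/\Z$ acts freely on $X'$.

Van Kampen's theorem gives $\pi_1(X')=\Z_5\times(\Z*\Z^3*\Z^3)$, and the fiber of $\phi_i$ represents $[\gamma_i]$. If $X'$ had a locally linear $\s^1$-action, Theorem \ref{obstruction} would give $[\gamma_1]=\pm[\gamma_2]$. This is false, since $3\not\equiv\pm1\pmod5$.

\vspace{2mm}

{\bf Part (b).} Let $M_1=T^3$, let $M_2$ be the aspherical Brieskorn homology sphere $\Sigma(2,3,7)$, and put
$$
X''=(\s^1\times M_1^\circ)\cup_\tau(\s^1\times M_2^\circ).
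$$
Collapsing the homology ball $M_2^\circ$ to $B^3$ gives a homology isomorphism $X''\to T^4$, because $\tau$ extends over $\s^1\times B^3$. So $X''$ has the cohomology ring of $T^4$, and it is spin. Ruberman and Strle \cite[Theorem A]{RS} proved that, on a spin homology $4$-torus, the Seiberg-Witten invariant of the $Spin^c$-structure with trivial determinant is congruent modulo $2$ to the cup product of a basis of $H^1$. For $X''$ this invariant is therefore odd.

Let the elements $q\in\Q/\Z$ of odd order act on $\s^1\times M_1^\circ$ by translation. On the boundary of the other piece the action reads $(\theta,x)\mapsto(\theta+q,\rho_qx)$. It extends freely by Lemma \ref{extend}, where we take $k$ with $2$-adic component $0$ and all other components $1$. For the involution, use $(x,y,z)\mapsto(-x,-y,z)$ on $T^3$ and the element of order two in the Seifert action on $M_2$. Each has a fixed circle, so we may choose the removed balls so that both involutions act on them by $\rho_{1/2}$. This commutes with $\tau$, and the two involutions glue to one on $X''$.

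It remains to exclude $\s^1$-actions. We have $\pi_1(X'')=\Z\times(\Z^3*\pi_1(M_2))$, and the fiber of $f_1$ generates the factor $\Z$, so Theorem \ref{obstruction} applies. Fix a spin structure on $X''$. A regular fiber of a map $\phi:X''\to\s^3$ is normally framed, and so defines a class in $\Omega_1^{Spin}=\Z_2$. This class depends only on the homotopy class of $\phi$, and is unchanged when $\phi$ is composed with an element of $O(4)$.

Move the fibers of $\phi_1$ and $\phi_2$ to the circle $\s^1\times\{x_0\}$ in the common boundary, where $x_0\in\s^2$ lies on the axis of rotation. Up to a constant, their framings differ by the loop $\rho_\theta$, which generates $\pi_1(SO(3))$. So the two classes in $\Omega_1^{Spin}$ are different. By Theorem \ref{obstruction}, $X''$ has no locally linear $\s^1$-action. \qed

\end{document}
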